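# Uniform estimates for oscillatory integrals in every dimension, via Thom–Sebastiani sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real analytic germ with a critical point. Let $-\alpha$ be the largest root of its reduced Bernstein–Sato polynomial, and let $\ell+1$ be the multiplicity of this root. We prove that oscillatory integrals are $O(\lambda^{-\alpha}\log^\ell\lambda)$ uniformly in every analytic deformation of $f$, in any number of variables. If the Milnor number is finite, the bound is uniform over all small smooth perturbations. As consequences, Arnold's uniform estimate conjecture holds for holomorphic phases in every dimension, and we obtain the exact uniform decay rate of every semiquasihomogeneous real phase.

## 1. Introduction

For a real phase $g$ and a compactly supported amplitude $\varphi$, put
$$I(\lambda;g,\varphi)=\int e^{i\lambda g(x)}\varphi(x)\,dx .$$
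Arnold [Ar] conjectured that the decay exponent of $I$ at a critical point of a phase $f$ remains valid, up to an arbitrary $\varepsilon>0$, uniformly for all nearby phases. Varchenko [Va] disproved this for real phases in three variables. This left the problem of finding a uniform estimate that does hold in higher dimensions.

### Previous results

- Arnold's estimate holds in one variable, by van der Corput's lemma. It holds for simple singularities (Duistermaat [Du]), and for parabolic and hyperbolic ones (Colin de Verdière [CdV], Karpushkin [K2]).
- Karpushkin [K1] proved it for all analytic phases in two variables. Ikromov and Müller [IM] treated linear perturbations of smooth phases of finite type in two variables.
- For quasihomogeneous phases, Karpushkin gave an inductive procedure which requires an analysis of the adjacent singularities. Bi, Cheng and Hua [BCH] carried it out for one cubic form in four variables.
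- In arbitrary dimension there are results for special phases and perturbations. These include monomials [K3], and linear perturbations of convex phases [BNW], of lattice wave phases [YZ], and of $\mathbb R$-nondegenerate phases of Newton distance greater than $2$ (Greenblatt; see [Gr]).
- Demailly–Kollár [DK] and Phong–Sturm [PS] proved stability theorems for the non-oscillatory integrals $\int|f|^{-2c}$ with $f$ holomorphic. Basu, Guo, Zhang and Zorin-Kranich [BGZZ] bound oscillatory integrals by volumes of sublevel sets. Their bound cannot give decay faster than $\lambda^{-1}$.

To my knowledge, the uniform exponent was not known in general dimension even for nonsingular cubic forms.

### New results

Let $f$ be a nonconstant holomorphic germ at $p\in\mathbb C^n$. Write $\tilde b_f(s)$ for the local Bernstein–Sato polynomial of $f-f(p)$ divided by $s+1$. It equals $1$ exactly when $p$ is not critical, and its roots are negative rational numbers [Ka].

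At a critical point, let $-\alpha$ be the largest root and $\ell+1$ its multiplicity. We call $(\alpha,\ell)$ the **type** of $f$. The number $\alpha$ is the *minimal exponent*, and $\alpha\le n/2$ by [S1]. The type of a real analytic germ is that of its complexification.

**Theorem A.** *Let $F(x,t)$ be real analytic and real valued near $0\in\mathbb R^n\times\mathbb R^r$. Suppose that $f=F(\cdot,0)$ has a critical point of type $(\alpha,\ell)$ at $0$, not necessarily isolated. Then there are neighbourhoods $V\subset\mathbb R^n$ and $T\subset\mathbb R^r$ of $0$, and a constant $C$, such that*
$$|I(\lambda;F(\cdot,t),\varphi)|\le C\lambda^{-\alpha}(\log\lambda)^{\ell}\,\|\varphi\|_{C^{n+1}}$$
*for all $\lambda\ge2$, $t\in T$ and $\varphi\in C_c^\infty(V)$.*

**Theorem B.** *Let $f$ be real analytic on a neighbourhood $U$ of $0\in\mathbb R^n$, with a critical point of type $(\alpha,\ell)$ at $0$.*

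1. *Suppose the Milnor number is finite. Then there are a neighbourhood $V$ of $0$ and positive constants $D,\delta,C$ such that*
$$|I(\lambda;g,\varphi)|\le C\lambda^{-\alpha}(\log\lambda)^\ell\,\|\varphi\|_{C^{n+1}}$$
*for all $\lambda\geq 2$, all $\varphi\in C_c^\infty(V)$, and all smooth real $g$ with $\|g-f\|_{C^D(U)}<\delta$.*
2. *In general, for each $\varepsilon>0$ the same holds with $\lambda^{-\alpha+\varepsilon}$ in place of $\lambda^{-\alpha}(\log\lambda)^\ell$.*

Thus Arnold's conjecture holds whenever the decay exponent of $f$ itself equals $\alpha$. In the following cases our exponent is optimal.

**Corollary C (Arnold's conjecture for holomorphic phases).** *Let $f$ be holomorphic on a neighbourhood $U$ of $0\in\mathbb C^n$, with a critical point of type $(\alpha,\ell)$ at $0$. For every $\varepsilon>0$ there are $V,\delta,C$ such that*
$$\Big|\int_{\mathbb C^n}e^{i\operatorname{Re}(\lambda g)}\varphi\Big|\le C|\lambda|^{-2\alpha+\varepsilon}\|\varphi\|_{C^{2n+1}}$$
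*for all complex $\lambda$ with $|\lambda|\ge2$, all $\varphi\in C_c^\infty(V)$, and all holomorphic $g$ with $\sup_U|g-f|<\delta$. The exponent $2\alpha$ cannot be increased, even for $g=f$.*

*If the critical point is isolated, or if $g$ ranges over an analytic deformation with finitely many parameters, then $|\lambda|^{\varepsilon}$ can be replaced by $(\log|\lambda|)^{2\ell}$.*

**Corollary D.** *Let $f$ be real analytic with $f(0)=0$ and $df(0)=0$.*

1. *Suppose $f$ is semiquasihomogeneous with weights $w_i\in(0,\frac12]$. That is, $f=f_0+(\text{terms of weighted degree}>1)$, where $f_0$ has weighted degree $1$ and an isolated complex critical point. Then Theorem B(1) holds with the bound $C\lambda^{-\sum w_i}\|\varphi\|_{C^{n+1}}$.*
2. *Suppose $f$ is convenient and nondegenerate over $\mathbb C$ for its Newton polyhedron, with Newton distance $\Delta$. Then Theorem B(1) holds with $\alpha=1/\Delta$.*

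*In both cases the exponent is optimal already for linear perturbations.*

For example, a form of degree $d\geq2$ in $n$ variables that is nonsingular over $\mathbb C$ has uniform decay rate exactly $\lambda^{-n/d}$.

I do not claim that $\alpha$ is the optimal uniform exponent of every real phase, since it also sees non-real singularities. Nor do I claim that the logarithmic powers are always optimal when $\ell>0$.

### Method

The starting point is Barlet's Thom–Sebastiani theorem for fibre integrals [Ba]. The fibre integrals of $f(x)+g(y)$ are convolutions, so their exponents and logarithmic degrees are obtained by adding those of $f$ and $g$, with shifts at integer exponents. After a Fourier transform, convolutions become products.

We use this principle in reverse, estimating a family through Thom–Sebastiani sums of its members. A moment $\int|I|^{2q}\,dt$ is a *single* oscillatory integral whose phase restricts at $t=0$ to a sum of $2q$ copies of $\pm f$. Types add under such sums, and restriction can only worsen the type. Letting $q\to\infty$ gives uniformity up to a factor $\lambda^\varepsilon$.

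To remove this loss, we add one more summand $z^ay$, which localizes the parameters at a prescribed power of $\lambda$. Subanalytic geometry shows that these localized averages control the supremum.

## 2. Two algebraic lemmas

Let $\beta>0$ and $k\in\mathbb N=\{0,1,\dots\}$. Write $f\succeq_p(\beta,k)$ if the germ of $f$ at $p$ is nonconstant, all roots of $\tilde b_f$ are $\le-\beta$, and $-\beta$ has multiplicity at most $k+1$.

This condition holds at every noncritical point. It is unchanged when $f$ is multiplied by a nonzero constant. It is also open in $p$: nearby critical points have the same critical value, and their local $b$-functions divide the one at $p$.

We use Saito's microlocal description of $\tilde b_f$ [S1], written after a Fourier transform. Suppose $f(p)=0$, let $\mathcal D$ be the ring of germs of holomorphic differential operators, and put
$$s=\lambda\partial_\lambda,\qquad \mathcal V_f=\mathcal D[s,\lambda^{-1}]e^{\lambda f}\subset\mathcal O[\lambda^{\pm1}]e^{\lambda f}.$$
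Then
$$\tilde b_f\ \text{ is the minimal polynomial of } s \text{ on } \mathcal V_f/\lambda^{-1}\mathcal V_f. \tag{1}$$
Moreover, $\mathcal V_f$ is finitely generated over $\mathcal D[\lambda^{-1}]$, because $\mathcal D[s]e^{\lambda f}\cong\mathcal D[s]f^s$ is finitely generated over $\mathcal D$ [Ka].

### Sums

The first lemma is the algebraic counterpart of Barlet's theorem and is essentially in [S1].

**Lemma 1.** *If $f\succeq_p(\beta,k)$ and $g\succeq_{p'}(\beta',k')$, then $h=f(x)+g(y)$ satisfies $h\succeq_{(p,p')}(\beta+\beta',k+k')$.*

*Proof.* We may assume that both points are critical with critical value $0$. Let $\mathcal W$ be the $\mathcal O_{x,y}$-span of the products $uv$ with $u\in\mathcal V_f$ and $v\in\mathcal V_g$. It is generated over $\mathcal D_{x,y}[\lambda^{-1}]$ by finitely many elements of $\mathcal O[\lambda^{\pm1}]e^{\lambda h}$. Hence $\lambda^{-j}\mathcal W\subset\lambda^{-1}\mathcal V_h$ for some $j\geq1$.

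Let $c$ be the minimal polynomial of $s\otimes1+1\otimes s$ on
$$(\mathcal V_f/\lambda^{-1}\mathcal V_f)\otimes_{\mathbb C}(\mathcal V_g/\lambda^{-1}\mathcal V_g).$$
By (1), its roots are $\le-\beta-\beta'$, and this value has multiplicity at most $k+k'+1$.

The Leibniz rule gives $c(s)\mathcal W\subset\lambda^{-1}\mathcal W$. Therefore $c(s+i)\lambda^{-i}\mathcal W\subset\lambda^{-i-1}\mathcal W$ for all $i$. By (1), $\tilde b_h$ divides $c(s)c(s+1)\cdots c(s+j-1)$, which proves the lemma. ∎

### Restriction

**Lemma 2.** *Let $G(x,z)$ be a holomorphic germ at $0$, where $x$ and $z$ are groups of variables, and let $g=G(\cdot,0)$. If $g\succeq_0(\beta,k)$, then $G\succeq_0(\beta,k)$.*

For the exponent alone, this is the restriction theorem of Mustață and Popa [MP]. We need the multiplicity too, and in the analytic category, so we give a proof. The use of the localization sequence follows [CDMO]. Related results on weights are in [Ol, SY].

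We first state the facts used. All statements concern stalks at $0$, and we assume $G(0)=0$. For a mixed Hodge module $M$, let $\iota_+M=\bigoplus_jM\partial_t^j\delta$ be its direct image under the graph of $G$. It carries the Hodge filtration $F_p=\bigoplus_jF_{p-j}M\,\partial_t^j\delta$ and the Kashiwara–Malgrange filtration $V^\bullet$. The Hodge filtration of $\mathcal O$ starts in degree $0$.

For $0\le\gamma<1$, put $\phi_\gamma M=\operatorname{gr}_V^\gamma\iota_+M$. This is a summand of the vanishing cycles, with weight filtration $W$ and nilpotent operator $N=\gamma-\partial_tt$. Saito's theory [S2, S3] gives the following.

- **(H1)** The functor $\phi_\gamma$ is exact, and the induced maps are bistrict for $(F,W)$. The functor $F_p\operatorname{gr}_V^{\gamma'}\iota_+$ is exact for every rational $\gamma'$. Also, $F_{p+j}\cap\operatorname{im}N^j=N^jF_p$.
- **(H2)** If $M$ is pure of weight $w$, then $W$ is the monodromy filtration of $N$. It is centred at $w-1$ if $\gamma>0$, and at $w$ if $\gamma=0$.
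- **(H3)** The graded pieces for $W$ decompose by strict support. A Hodge module supported on a hypersurface $z=0$ satisfies $zF_p\subset F_{p-1}$.

We also use three facts from [DLY, §2.2], the second of which is due to Sabbah. The section $\partial_t^j\delta\in\iota_+\mathcal O$ has $b$-function $(s+1)\tilde b_G(s-j)$. A section lies in $V^\gamma$ exactly when all roots of its $b$-function are $\le-\gamma$. In that case $N^i$ kills its class in $\operatorname{gr}^\gamma_V$ exactly when $-\gamma$ has multiplicity at most $i$. Together they give:

- **(H4)** Suppose all roots of $\tilde b_G$ are $\le-p-\gamma$, where $p\in\mathbb N$ and $0\le\gamma<1$. Then $F_p\iota_+\mathcal O\subset V^\gamma$ and $F_{p-1}\phi_\gamma\mathcal O=0$. The class of $\partial_t^p\delta$ generates $F_p\phi_\gamma\mathcal O$ over $\mathcal O$. The least $i\ge0$ such that $N^i$ kills this class is the multiplicity of $-p-\gamma$ in $\tilde b_G$.

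*Proof of Lemma 2.* By induction, $z$ is a single variable. We may assume that $0$ is critical for $G$, and hence for $g$. Let the types be $(\alpha_G,\ell_G)$ and $(\alpha_g,\ell_g)$. If $\alpha_G>\alpha_g$ there is nothing to prove. So assume $\alpha_G\le\alpha_g$. We show that $\alpha_G=\alpha_g$ and $\ell_G\le\ell_g$.

Write $\alpha_G=p+\gamma$ with $p\in\mathbb N$ and $0\le\gamma<1$. Consider
$$0\to\mathcal O\to\mathcal O[z^{-1}]\to\mathcal Q\to0 .$$
Here $F_0\mathcal O[z^{-1}]=z^{-1}\mathcal O$. The module $\mathcal Q$ is the direct image of the structure sheaf of $\{z=0\}$, with generator $[z^{-1}]$, and it is pure of weight one more than $\mathcal O$. Direct image by this closed embedding is compatible with $F$, $V$ and $N$, so (H4) for $g$ describes $\mathcal Q$.

Applying $\phi_\gamma$ gives an exact sequence
$$0\to A\to B\to C\to0 .$$
By (H2), the weight filtrations of $A$ and $C$ are monodromy filtrations centred at $w$ and $w+1$ respectively, for some $w$.

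*Step 1: the exponents agree.* By (H4), the functor $F_p\operatorname{gr}_V^{\gamma'}\iota_+$ kills $\mathcal O$ and $\mathcal Q$ for every $\gamma'<\gamma$. By (H1) it also kills $\mathcal O[z^{-1}]$. Hence $z^{-1}\partial_t^p\delta\in V^\gamma$.

Let $b\in F_pB$ be the class of this section, let $c\in C$ be the image of $b$, and put $a=zb$. By (H4), we have $F_pA=\mathcal Oa\ne0$ and $F_pC=\mathcal Oc$, while $F_{p-1}A=F_{p-1}C=0$. Consequently
$$F_{p-1}B=0,\qquad F_pB=\mathcal Ob,\qquad F_pA=zF_pB .$$
Nakayama's lemma now forces $c\neq0$. By (H4), $\alpha_g=p+\gamma=\alpha_G$.

*Step 2: weights detect nilpotency.* We claim that for $v\in F_pA$ and $j\ge-1$,
$$v\in W_{w+j}A\iff N^{j+1}v=0. \tag{2}$$
Every monodromy filtration centred at $w$ satisfies
$$\ker N^{j+1}\subset W_{w+j},\qquad N^{j+1}W_{w+j}\subset W_{w-j-2}\subset\operatorname{im}N^{j+2}.$$
So if $v\in W_{w+j}$, then by (H1)
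$$N^{j+1}v\in F_{p+j+1}\cap\operatorname{im}N^{j+2}=N^{j+2}F_{p-1}=0.$$
This proves (2). The same argument applies to $C$, with $w+1$ in place of $w$.

*Step 3: the multiplicities.* Put $m=w+1+\ell_g$. By Step 2 and (H4), $c\in W_mC\setminus W_{m-1}C$. Bistrictness gives $F_pB=(F_p\cap W_m)B+zF_pB$. Hence $F_pB\subset W_mB$ by Nakayama's lemma.

By (H3), write $\operatorname{gr}_m^WB=B'\oplus B''$, where $B''$ is supported on $z=0$ and $B'$ has no nonzero quotient supported there. Then $B'$ maps to zero in $\operatorname{gr}^W_mC$. The class of $c$ in $\operatorname{gr}^W_mC$ is nonzero, so $F_pB''\ne0$.

The module $F_pB'\oplus F_pB''$ is generated by the class of $b$. A cyclic module over a local ring is indecomposable, so $F_pB'=0$. Also $zF_pB''\subset F_{p-1}B''=0$. Therefore
$$a=zb\in W_{m-1}B\cap A=W_{w+\ell_g}A.$$
By (2), $N^{\ell_g+1}a=0$. By (H4), $\ell_G\le\ell_g$. ∎

## 3. Estimates for a single phase

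In this section $H$ is a real analytic function on an open subset of $\mathbb R^d$.

**Lemma 3.** *Suppose $H(p)=0$ and $H\succeq_p(\beta,k)$. There are a compact neighbourhood $K$ of $p$ and positive constants $\delta,L_0,C$ with the following property. For each smooth $\Phi$ supported in $K$, there is a polynomial $Q_\Phi$ of degree at most $k$ such that*
$$|\lambda^\beta I(\lambda;H,\Phi)-Q_\Phi(\log\lambda)|\le C\lambda^{-\delta}\|\Phi\|_{C^{L_0}}\qquad(\lambda\ge1).$$

*Proof.* If $p$ is not critical, integrate by parts and take $Q_\Phi=0$.

Otherwise, for small $K$ there is the classical asymptotic expansion [Ma1], [AGV, vol. II]
$$I(\lambda;H,\Phi)\sim\sum_{r\in q^{-1}\mathbb N}\lambda^{-r}P_{r,\Phi}(\log\lambda),\qquad \deg P_{r,\Phi}<d,$$
with $q$ independent of $\Phi$. It can be differentiated termwise, since $\partial_\lambda I(\lambda;H,\Phi)=I(\lambda;H,iH\Phi)$. By the Banach–Steinhaus theorem, the coefficients are distributions in $\Phi$, and each remainder estimate holds with some $C^L$ norm of $\Phi$.

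Let $r$ be the least exponent that occurs for some $\Phi$, if any does. By (1), $\tilde b_H(s)e^{\lambda H}\in\lambda^{-1}\mathcal V_H$, and we may assume that this relation holds near $K$. Replace $\lambda$ by $i\lambda$, integrate against $\Phi$, and integrate by parts. This gives a finite sum
$$\tilde b_H(\lambda\partial_\lambda)I(\lambda;H,\Phi)=\sum_{j\ge1,\ m\ge0}\lambda^{-j}(\lambda\partial_\lambda)^mI(\lambda;H,\Phi_{jm}),$$
with each $\Phi_{jm}$ supported in $K$.

Only exponents $\ge r+1$ occur on the right. Hence $\tilde b_H(\lambda\partial_\lambda)$ kills $\lambda^{-r}P_{r,\Phi}(\log\lambda)$. So $-r$ is a root of $\tilde b_H$ of multiplicity greater than $\deg P_{r,\Phi}$. Thus $r\ge\beta$, and if $r=\beta$ the degree is at most $k$. ∎

The next lemma is the moment argument.

**Lemma 4.** *Let $\chi\in C_c^\infty$ be real, and suppose $H\succeq_p(\beta,k)$ for all $p\in\operatorname{supp}\chi$. For every $\varepsilon>0$ there are $\eta,C>0$ such that*
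$$|I(\lambda;H+v\cdot x,\chi)|\le C\lambda^{-\beta+\varepsilon}\qquad(|v|\le\eta,\ \lambda\ge1).$$

*Proof.* Write $E(v)=I(\lambda;H+v\cdot x,\chi)$ and fix an integer $q\geq1$. For a cutoff $\psi\ge0$, the moment $\int|E|^{2q}\psi\,dv$ is an oscillatory integral in $(x_1,\dots,x_{2q},v)$ with phase
$$\sum_{j=1}^{2q}(-1)^j\big(H(x_j)+v\cdot x_j\big).$$
At $v=0$ this is a Thom–Sebastiani sum. By Lemmas 1 and 2, the full phase is $\succeq(2q\beta,2qk)$ at every point of $(\operatorname{supp}\chi)^{2q}\times\{0\}$.

Take $\psi$ with sufficiently small support and equal to $1$ on some ball $|v|\le2\eta$. Lemma 3 and a partition of unity give
$$\int_{|v|\le2\eta}|E|^{2q}\,dv\le C_q\lambda^{-2q\beta+1}.$$

Let $|v_0|\le\eta$ and $\mu=|E(v_0)|$. Since $|E|\le C$ and $|\nabla E|\le C\lambda$, we have $|E|\ge\mu/2$ on a ball about $v_0$ of radius $c\mu/\lambda\le\eta$. Therefore
$$\mu^{2q+d}\le C_q'\lambda^{-2q\beta+d+1}.$$
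Now take $q$ large. ∎

We will apply Lemma 3 to infinitely many phases, using a cutoff of fixed finite smoothness. We therefore need an explicit bound on the number of derivatives.

**Proposition 5.** *Suppose $H\succeq_p(\beta,k)$ at every point $p$ of a compact set $K$, and let $N>d+\beta$ be an integer. There are a neighbourhood $K'$ of $K$ and a constant $C$ such that*
$$|I(\lambda;H,\Phi)|\le C\lambda^{-\beta}\log^k(2+\lambda)\,\|\Phi\|_{C^N}$$
*for all $\lambda>0$ and $\Phi\in C_c^N(K')$.*

*Proof.* The case $\lambda\le1$ is trivial. By a partition of unity we may work near one point $p$, and we may assume $H(p)=0$. Fix a real smooth cutoff $\chi$ of small support, equal to $1$ near $p$. For $\xi\in\mathbb R^d$ put
$$E_\xi(\lambda)=\lambda^\beta I(\lambda;H,e^{i\xi\cdot x}\chi),\qquad R=2+|\xi|.$$

Take $\delta,L_0$ from Lemma 3 and put $L=\max(1,L_0/\delta)$. There is then a polynomial $Q_\xi$ of degree at most $k$ with
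$$|E_\xi(\lambda)-Q_\xi(\log\lambda)|\le C\qquad(\lambda\ge R^L). \tag{3}$$

Apply Lemma 4 with $\varepsilon=\beta/(2L)$ when $|\xi|\le\eta\lambda$. When $|\xi|>\eta\lambda$, use the trivial bound $|E_\xi|\le C\lambda^\beta$. In both cases
$$|E_\xi(\lambda)|\le CR^\beta\qquad(1\le\lambda\le R^{2L}). \tag{4}$$

Put $Y=L\log R\ge\log2$. By (3) and (4), $|Q_\xi|\le CR^\beta$ on $[Y,2Y]$. Equivalence of norms on polynomials of degree at most $k$ gives $|Q_\xi(y)|\le CR^\beta(y/Y)^k$ for $y\ge Y$. Hence
$$|E_\xi(\lambda)|\le CR^\beta\log^k(2+\lambda)\qquad(\lambda\geq1).$$

If $\Phi$ is supported where $\chi=1$, the result follows by Fourier inversion, because $\int|\hat\Phi(\xi)|(2+|\xi|)^\beta d\xi\le C\|\Phi\|_{C^N}$. ∎

## 4. Proof of Theorem A

### Step 1. Reduction to one amplitude

Replace $F$ by $F(x,t)+v\cdot x$, and include $v$ among the parameters. We again denote the parameters by $t\in\mathbb R^r$.

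Choose a ball $U$ and a cube $T_0$, both open and centred at $0$, such that $F$ is analytic near $\overline U\times\overline{T_0}$ and $f\succeq_x(\alpha,\ell)$ for all $x\in\overline U$. Put
$$d=r+1,\qquad M=n+1,\qquad N=3n+d+4.$$
Fix a real semialgebraic function $\chi\in C_c^N(U)$ equal to $1$ on a ball $V$ about $0$. For instance, take a piecewise polynomial function of $|x|^2$. Write $I(\lambda,t)=I(\lambda;F(\cdot,t),\chi)$.

It suffices to prove
$$|I(\lambda,t)|\le C\lambda^{-\alpha}(\log\lambda)^\ell\quad\text{for large }\lambda\text{ and small }t. \tag{5}$$
Indeed, write $\varphi\in C_c^\infty(V)$ as
$$\varphi(x)=(2\pi)^{-n}\chi(x)\int\hat\varphi(\xi)e^{i\xi\cdot x}d\xi.$$
For $|\xi|\le\eta\lambda$ with $\eta$ small, apply (5) with $v=\xi/\lambda$. For $|\xi|>\eta\lambda$, the integral in $x$ is $O(1)$, and hence $O(|\xi|^\alpha\lambda^{-\alpha})$. Finally,
$$\int|\hat\varphi(\xi)|(1+|\xi|)^\alpha d\xi\le C\|\varphi\|_{C^{n+1}}$$
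by Cauchy–Schwarz and Plancherel, since $\alpha\le n/2$.

### Step 2. A constructible majorant

A function is *constructible* if it is a polynomial in globally subanalytic functions and logarithms of positive globally subanalytic functions. Parameter integrals of integrable globally subanalytic functions are constructible ([CLR]; [CM, Theorem 1.3]). Constructible functions are definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [DMM].

For $\tau>0$ and $t\in\overline{T_0}$, put
$$J(\tau,t)=\int_0^\infty|I(\theta/\tau,t)|^2\,\theta^Me^{-\theta}d\theta .$$
Integrating in $\theta$ first gives
$$J(\tau,t)=M!\iint\operatorname{Re}\Big(1-i\,\frac{F(x,t)-F(x',t)}{\tau}\Big)^{-M-1}\chi(x)\chi(x')\,dx\,dx'.$$
Thus $J$ is nonnegative, bounded, continuous and constructible. We claim that
$$|I(1/\tau,t)|^2\le CJ(\tau,t). \tag{6}$$

To prove this we adapt the monotonicity argument of [BGZZ]. For real $s$ put
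$$
\begin{aligned}
K(s)&=\int_0^\infty I(\theta/\tau,t)\,\theta^Me^{-\theta}e^{-is\theta}d\theta\\
&=M!\int\big(1+is-iF(x,t)/\tau\big)^{-M-1}\chi(x)\,dx .
\end{aligned}
$$
By Cauchy–Schwarz, $|K|^2\le M!\,J$.

The real and imaginary parts of $K$ are constructible in $(s,\tau,t)$. By o-minimality, their number of intervals of monotonicity in $s$ is bounded independently of $(\tau,t)$. Hence $\int|K'|\,ds\le C\sup|K|$. Fourier inversion at $\theta=1$ and an integration by parts give
$$e^{-1}|I(1/\tau,t)|=\frac1{2\pi}\Big|\int K(s)e^{is}ds\Big|\le\frac1{2\pi}\int|K'|\,ds .$$
This proves (6).

It remains to show that, near $(\tau,t)=(0,0)$,
$$J(\tau,t)\le C\tau^{2\alpha}|\log\tau|^{2\ell}. \tag{7}$$

### Step 3. Monomial coordinates

Let $\Omega=(0,1)\times T_0\subset\mathbb R^d$. Let $g_1,\dots,g_m$ be the subanalytic functions in a constructible expression for $J$, together with the coordinate $\tau$. They are analytic on a dense open subanalytic set $\Omega'\subset\Omega$.

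The closure of their joint graph over $\Omega'$ is a compact subanalytic subset of $\mathbb R^d\times(\mathbb{RP}^1)^m$ of dimension $d$. By the uniformization theorem [BM, Theorem 0.1], it is the image of a compact analytic manifold $Y$ of dimension $d$ under an analytic map. Let $\pi:Y\to\overline\Omega$ be the induced map. Discard the components on which $\pi$ has generic rank less than $d$. The image of the remaining components is closed and dense, so $\pi$ is still surjective.

On the dense set $\pi^{-1}(\Omega')$, each $g_j\circ\pi$ agrees with an analytic map $Y\to\mathbb{RP}^1$. By Hironaka's resolution, we may assume that locally, in one system of coordinates $u$, each of these maps is either zero or a Laurent monomial times a unit.

Since $Y$ is compact and $J$ is continuous, it suffices to prove (7) after pullback, near each point of $\pi^{-1}(0)$ and on each open orthant. After reflections, we work on a small cube $(0,\eta_0)^d$. Write
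$$\pi(u)=(\tau(u),\gamma(u)),\qquad\gamma(0)=0,\qquad\tau(u)=u^A\cdot(\text{positive unit}),$$
where $A\in\mathbb N^d\setminus\{0\}$. After a substitution $u_i\mapsto u_i^q$, we may assume $2\alpha A\in\mathbb N^d$. Then
$$h(u):=u^{-2\alpha A}J(\pi(u))=\sum_\kappa h_\kappa(u)(\log u)^\kappa=\sum_\rho u^\rho P_\rho(\log u). \tag{8}$$
Here $\kappa$ runs over a finite subset of $\mathbb N^d$, each $h_\kappa$ is a convergent power series divided by a monomial, and the $P_\rho$ are polynomials of bounded degree.

We must prove $h\le C|\log u^A|^{2\ell}$ near $0$. We may assume $h\not\equiv0$.

### Step 4. Averages along monomial curves

For $w\in\mathbb N^d\setminus\{0\}$, write $cz^w=(c_1z^{w_1},\dots,c_dz^{w_d})$ and put $a=w\cdot A$.

**Claim.** *For each such $w$ there is a closed cube $B\subset(0,\eta_0)^d$ with nonempty interior such that, as $\sigma\to0^+$,*
$$\frac1\sigma\int_\sigma^{2\sigma}\!\!\int_Bh(cz^w)\,dc\,dz=
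\begin{cases}O(|\log\sigma|^{2\ell})&\text{if }a>0,\\ O(1)&\text{if }a=0.\end{cases}\tag{9}$$

If $a=0$, this follows from the boundedness of $J$.

Let $a>0$, and consider the following phase in $2n+d+2$ variables:
$$H(x,x',c,z,y)=F(x,\gamma(cz^w))-F(x',\gamma(cz^w))+z^ay .$$
Its restriction to $c=0$ is the Thom–Sebastiani sum
$$f(x)-f(x')+z^ay.$$
The monomial $z^ay$ has reduced $b$-function $\prod_{j=1}^a(s+j/a)$, so its type is $(1/a,0)$. By Lemmas 1 and 2,
$$H\succeq(2\alpha+1/a,\ 2\ell)\quad\text{at every point of }(\operatorname{supp}\chi)^2\times\{0\}.$$
Since $2\alpha+1/a\le n+1$, Proposition 5 applies with the integer $N$ fixed in Step 1.

Choose a smooth $\psi(c,z)\ge0$ of small support, equal to $1$ on $[-\eta,\eta]^{d+1}$ for some $0<\eta<\eta_0$. Put $B=[\eta/2,\eta]^d$. Choose an even smooth $\zeta(y)$ of small support with $\hat\zeta\ge0$ everywhere and $\hat\zeta\ge1$ on $[-1,1]$. A multiple of the self-convolution of a narrow even bump has these properties.

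For $2\sigma\le\eta$ and $\lambda>0$, put $R=1+\lambda(2\sigma)^a$ and
$$\Phi=\chi(x)\chi(x')\psi(c,z)\,R\zeta(Ry).$$
Then $\|\Phi\|_{C^N}\le CR^{N+1}$, and
$$I(\lambda;H,\Phi)=\iint|I(\lambda,\gamma(cz^w))|^2\,\psi(c,z)\,\hat\zeta(\lambda z^a/R)\,dc\,dz .$$
The integrand is nonnegative, and $\psi\,\hat\zeta(\lambda z^a/R)\ge1$ on $B\times[\sigma,2\sigma]$. Proposition 5 therefore gives
$$\int_\sigma^{2\sigma}\!\!\int_B|I(\lambda,\gamma(cz^w))|^2\,dc\,dz\le C(1+\lambda\sigma^a)^{N+1}\lambda^{-2\alpha-1/a}\log^{2\ell}(2+\lambda). \tag{10}$$

On $B\times[\sigma,2\sigma]$, both $\tau(cz^w)$ and $(cz^w)^A$ are comparable to $\sigma^a$. So for some $\nu>0$,
$$J(\pi(cz^w))\le C\int_0^\infty|I(\lambda,\gamma(cz^w))|^2(\lambda\sigma^a)^Me^{-\nu\lambda\sigma^a}\sigma^a\,d\lambda .$$
Integrate over $B\times[\sigma,2\sigma]$, insert (10), and substitute $\theta=\lambda\sigma^a$. The result is at most
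$$C\sigma^{2a\alpha+1}\int_0^\infty(1+\theta)^{N+1}\theta^{M-2\alpha-1/a}e^{-\nu\theta}\log^{2\ell}(2+\theta\sigma^{-a})\,d\theta .$$
Since $M\ge2\alpha+1/a$, this is $O(\sigma^{2a\alpha+1}|\log\sigma|^{2\ell})$. Dividing by $\sigma^{2a\alpha+1}$ proves (9).

### Step 5. From averages to a pointwise bound

Fix $w\in\mathbb N^d\setminus\{0\}$. Put $e=\min\{w\cdot\rho:P_\rho\ne0\}$. Let $k$ be the largest degree in $Z$ of $P_\rho(L+Zw)$ among the $\rho$ attaining this minimum, where $L\in\mathbb R^d$ is a variable. By (8),
$$h(cz^w)=z^e|\log z|^k\big(g(c)+o(1)\big)\qquad(z\to0^+),$$
uniformly for $c\in B$.

The function $g$ is a nonzero polynomial in $\log c$ whose coefficients are convergent Laurent series. The monomials in $\log c$ are linearly independent over such series, as analytic continuation around the coordinate hyperplanes shows. So $g$ is a nonzero analytic function. Since $h\ge0$, we have $g\ge0$, and hence $\int_Bg>0$. Comparing with (9), we obtain:

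> Always $e\ge0$. If $e=0$, then $k\le2\ell$. If $e=0$ and $w\cdot A=0$, then $k=0$.

First take $w$ to be the $i$-th basis vector. It follows that every $\rho$ occurring in (8) has $\rho_i\ge0$. It also follows that if $\rho_i=A_i=0$, then $P_\rho$ does not depend on its $i$-th variable.

Next fix an occurring $\rho$ and let $S=\{i:\rho_i=0\}$. If $S\neq\emptyset$, then every $w$ with support $S$ has $e=0$, and $\rho$ attains this minimum. Such vectors $w$ are Zariski dense in $\mathbb R^S$. Hence $P_\rho$ has total degree at most $2\ell$ in the variables indexed by $S$.

Now let $u^\rho(\log u)^\kappa$ be any monomial occurring in (8). Its factors with $i\notin S$ are bounded near $0$. The remaining factors form a product of at most $2\ell$ logarithms $\log u_i$, each with $A_i\ge1$. Therefore
$$|u^\rho(\log u)^\kappa|\le C_{\rho,\kappa}|\log u^A|^{2\ell}\quad\text{near }0 .$$

Finally, by Dickson's lemma, each power series $h_\kappa$ is a *finite* linear combination, with convergent power series as coefficients, of monomials $u^\rho$ that occur in it. Thus $h\le C|\log u^A|^{2\ell}$ near $0$. This proves (7), hence (5), and so Theorem A. ∎

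## 5. Proof of Theorem B

**Part 1.** Let $e_1,\dots,e_\mu$ be a monomial basis of the local algebra of $f$, and put $\mathcal F(x,s)=f(x)+\sum s_je_j(x)$. By the versality theorem [AGV, vol. I, §8], every smooth deformation $G(x,t)$ of $f$ has the form
$$G(x,t)=\mathcal F(\psi(x,t),s(t))$$
near $0$, with $\psi$ and $s$ smooth, $\psi(x,0)=x$ and $s(0)=0$. Changing variables and applying Theorem A to $\mathcal F$, we see that the estimate of Theorem A holds for every smooth deformation $G$.

Suppose Part 1 fails. Then for each large $j$ there are a smooth $g_j$ with $\|g_j-f\|_{C^j(U)}<2^{-j^2}$, an amplitude supported in $|x|<1/j$, and a number $\lambda_j\ge2$, which together violate the estimate with constant $j$.

Choose $\omega\in C_c^\infty((\frac34,\frac32))$ with $\omega(1)=1$, and put
$$G(x,t)=f(x)+\sum_j\omega(2^jt)\,\big(g_j(x)-f(x)\big).$$
For $j\ge k$, the $j$-th term has $C^k$ norm $O_k(2^{jk-j^2})$. So $G$ is a smooth deformation of $f$, and $G(\cdot,2^{-j})=g_j$. This contradicts the previous paragraph.

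**Part 2.** Choose $D\ge n+1$ with $(2n+1)/D<\varepsilon$. Apply Theorem A to the family $f+P$, where $P$ ranges over the polynomials of degree less than $D$. Take $V$ to be a ball.

Put $\varrho=\lambda^{-1/D}$. Using a partition of unity at scale $\varrho$, split $\varphi$ into $O(\varrho^{-n})$ pieces $\varphi_j$. Each piece is supported in $V$, within distance $O(\varrho)$ of a point $x_j\in V$.

Let $P_j$ be the Taylor polynomial of $g-f$ at $x_j$ of degree $D-1$. Its coefficients are $O(\delta)$, so Theorem A applies to $f+P_j$ when $\delta$ is small.

On $\operatorname{supp}\varphi_j$, the derivatives of $\lambda(g-f-P_j)$ of order $k\le n+1$ are $O(\lambda\varrho^{D-k})=O(\varrho^{-k})$. Hence the amplitude $\varphi_je^{i\lambda(g-f-P_j)}$ has $C^{n+1}$ norm $O(\varrho^{-n-1}\|\varphi\|_{C^{n+1}})$. Summing over $j$ gives
$$|I(\lambda;g,\varphi)|\le C\lambda^{(2n+1)/D}\lambda^{-\alpha}(\log\lambda)^\ell\|\varphi\|_{C^{n+1}},$$
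which proves Part 2. ∎

## 6. Proofs of the corollaries

**Proof of Corollary C.** Assume $f(0)=0$. In suitable linear coordinates, the complexification of $\operatorname{Re}(e^{i\theta}f)$ is
$$\tfrac12e^{i\theta}f(z)+\tfrac12e^{-i\theta}\bar f(z'),$$
where $\bar f$ has the conjugate Taylor coefficients. By Lemma 1, this is $\succeq_0(2\alpha,2\ell)$. The upper bounds now follow from Theorems A and B on $\mathbb R^{2n}$, Cauchy's estimates, and compactness of the circle of angles $\theta=\arg\lambda$.

For optimality, put $E(\lambda)=\int e^{i\operatorname{Re}(\lambda f)}\varphi$, and suppose $E(\lambda)=O(|\lambda|^{-2c})$ with $c>\alpha$. For small negative $s$, the Fourier transform of $|w|^{2s}$ on $\mathbb C$ gives
$$\frac1{\Gamma(s+1)}\int|f|^{2s}\varphi=\frac{4^s}{\pi\,\Gamma(-s)}\int_{\mathbb C}|\lambda|^{-2s-2}E(\lambda)\,d^2\lambda .$$
The right side is holomorphic for $-c<\operatorname{Re}s<0$. However, by [DLY, Theorem 1.1], every neighbourhood of $0$ supports some $\varphi$ for which the left side has a pole at $s=-\alpha$. For that $\varphi$, no such $c$ exists. ∎

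**Proof of Corollary D.** In both cases the Milnor number is finite. Then $\alpha$ is the smallest spectral number, and $\ell+1$ is at most the size of the largest Jordan block of the monodromy ([Ma2]; [AGV, vol. II]).

In case 1, the smallest spectral number is $\sum w_i$ and the monodromy has finite order, so the type is $(\sum w_i,0)$. In case 2, $\alpha=1/\Delta$ by [S4]. The upper bounds follow from Theorem B.

For optimality we use a Knapp example. In both cases there are weights $w_i>0$ with $\sum w_i=\alpha$ such that every monomial of $f$ has weighted degree at least $1$. In case 2 they come from a supporting hyperplane of the Newton polyhedron at $(\Delta,\dots,\Delta)$.

Let $\varphi_0\ge0$ be a nonzero bump function with sufficiently small support about $0$. Put $\varphi_\lambda(x)=\varphi_0(\lambda^{w_1}x_1,\dots,\lambda^{w_n}x_n)$. Then $|\lambda f|\le1$ on $\operatorname{supp}\varphi_\lambda$, and $\|\hat\varphi_\lambda\|_{L^1}$ does not depend on $\lambda$. For a smooth cutoff $\chi$ equal to $1$ near $0$ and large $\lambda$, Fourier inversion gives
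$$c\lambda^{-\alpha}\le|I(\lambda;f,\chi\varphi_\lambda)|\le C\sup_{v\in\mathbb R^n}|I(\lambda;f+v\cdot x,\chi)| .$$

Given $\eta>0$, take $\chi$ supported where $|\nabla f|<\eta/2$. The integrals with $|v|\ge\eta$ then decay rapidly, uniformly in $v$. So the supremum over $|v|<\eta$ is at least $c'\lambda^{-\alpha}$ for all large $\lambda$. ∎

## References

- [Ar] V. I. Arnold, Remarks on the method of stationary phase and Coxeter numbers, *Uspekhi Mat. Nauk* 28:5 (1973).
- [AGV] V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of Differentiable Maps*, I–II, Birkhäuser, 1985, 1988.
- [Ba] D. Barlet, Un théorème à la "Thom–Sebastiani" pour les intégrales-fibres, arXiv (2008); *Ann. Inst. Fourier* 60 (2010).
- [BCH] C. Bi, J. Cheng, B. Hua, Sharp dispersive estimates for the wave equation on the 5-dimensional lattice graph, arXiv:2406.00949.
- [BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, A stationary set method for estimating oscillatory integrals, *J. Eur. Math. Soc.*, doi:10.4171/JEMS/1506.
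- [BM] E. Bierstone, P. Milman, Semianalytic and subanalytic sets, *Publ. Math. IHÉS* 67 (1988).
- [BNW] J. Bruna, A. Nagel, S. Wainger, Convex hypersurfaces and Fourier transforms, *Ann. of Math.* 127 (1988).
- [CDMO] Q. Chen, B. Dirks, M. Mustață, S. Olano, V-filtrations and minimal exponents for local complete intersections, *J. Reine Angew. Math.* 811 (2024).
- [CdV] Y. Colin de Verdière, Nombre de points entiers dans une famille homothétique de domaines de $\mathbb R^n$, *Ann. Sci. ENS* 10 (1977).
- [CLR] G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, *Illinois J. Math.* 44 (2000).
- [CM] R. Cluckers, D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, *Duke Math. J.* 156 (2011).
- [DK] J.-P. Demailly, J. Kollár, Semi-continuity of complex singularity exponents and Kähler–Einstein metrics on Fano orbifolds, *Ann. Sci. ENS* 34 (2001).
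- [DLY] D. Davis, A. C. Lőrincz, R. Yang, Archimedean zeta functions, singularities, and Hodge theory, arXiv:2412.07849.
- [DMM] L. van den Dries, A. Macintyre, D. Marker, The elementary theory of restricted analytic fields with exponentiation, *Ann. of Math.* 140 (1994).
- [Du] J. J. Duistermaat, Oscillatory integrals, Lagrange immersions and unfolding of singularities, *Comm. Pure Appl. Math.* 27 (1974).
- [Gr] M. Greenblatt, Oscillatory integrals and weighted gradient flows, arXiv:2403.12751.
- [IM] I. A. Ikromov, D. Müller, Uniform estimates for the Fourier transform of surface carried measures in $\mathbb R^3$ and an application to Fourier restriction, *J. Fourier Anal. Appl.* 17 (2011).
- [K1] V. N. Karpushkin, A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables, *J. Soviet Math.* 35 (1986).
- [K2] V. N. Karpushkin, Uniform estimates of oscillatory integrals with parabolic or hyperbolic phases, *J. Soviet Math.* 33 (1986).
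- [K3] V. N. Karpushkin, Four theorems on uniform estimates of oscillatory integrals, *Vestnik Moskov. Univ. Ser. 1* (2014), no. 3.
- [Ka] M. Kashiwara, B-functions and holonomic systems, *Invent. Math.* 38 (1976).
- [Ma1] B. Malgrange, Intégrales asymptotiques et monodromie, *Ann. Sci. ENS* 7 (1974).
- [Ma2] B. Malgrange, Le polynôme de Bernstein d'une singularité isolée, *Lecture Notes in Math.* 459 (1975).
- [MP] M. Mustață, M. Popa, Hodge ideals for $\mathbb Q$-divisors, V-filtration, and minimal exponent, *Forum Math. Sigma* 8 (2020).
- [Ol] S. Olano, Weighted Hodge ideals of reduced divisors, *Forum Math. Sigma* 11 (2023).
- [PS] D. H. Phong, J. Sturm, Algebraic estimates, stability of local zeta functions, and uniform estimates for distribution functions, *Ann. of Math.* 152 (2000).
- [S1] M. Saito, On microlocal b-function, *Bull. Soc. Math. France* 122 (1994).
- [S2] M. Saito, Modules de Hodge polarisables, *Publ. RIMS* 24 (1988).
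- [S3] M. Saito, Mixed Hodge modules, *Publ. RIMS* 26 (1990).
- [S4] M. Saito, Exponents and Newton polyhedra of isolated hypersurface singularities, *Math. Ann.* 281 (1988).
- [SY] C. Schnell, R. Yang, Higher multiplier ideals, arXiv:2309.16763.
- [Va] A. N. Varchenko, Newton polyhedra and estimates of oscillatory integrals, *Funktsional. Anal. i Prilozhen.* 10:3 (1976).
- [YZ] Z. You, X. Zhan, Sharp dispersive estimates for wave equation on lattice graphs with high dimension, arXiv:2609.05930.
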